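\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{A solution of the Painlev\'e problem for the Zygmund class}
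\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the compact sets $E\subset\C$ that are removable for holomorphic functions in the Zygmund class. A set is nonremovable if and only if it supports a nonzero positive Zygmund measure, and this happens if and only if
$$
\calC(E)>0,
$$
where the content $\calC(E)$ is computed by an explicit recursion from the list of grid squares meeting $E$. The Zygmund analytic capacity is comparable to this content. The same criterion describes the sets supporting a Zygmund measure in every dimension. We then prove that removability is preserved by all bilipschitz maps whose Jacobian has modulus of continuity $O(\omega)$ if and only if
$$
\int_0\frac{\omega(t)^2}{t\sqrt{\log(1/t)}}\,dt<\infty .
$$
In particular, it is not invariant under $C^1$ diffeomorphisms. We also obtain a Vitushkin-type criterion for holomorphic approximation in the Zygmund norm. The proofs pass from a Besov space of smoothness zero to a martingale of Whitney averages, whose drift under a change of measure is controlled by a Haar energy.
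\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{Zygmund class} $\Lambda_*$ consists of the bounded continuous functions $f:\C\to\C$ such that
$$
\|f\|_*:=\sup_{z\in\C,\ h\ne0}\frac{|f(z+h)+f(z-h)-2f(z)|}{|h|}<\infty .
$$
It is normed by $\|f\|_{\Lambda_*}:=\|f\|_\infty+\|f\|_*$. A compact set $E\subset\C$ is \emph{removable} if every $f\in\Lambda_*$ that is holomorphic off $E$ is constant. The associated capacity is
$$
\gamma_*(E):=\sup\left\{|f'(\infty)|:\ f\in\Lambda_*\text{ holomorphic off }E,\ f(\infty)=0,\ \|f\|_*\le1\right\},
$$
where $f'(\infty)=\lim_{z\to\infty}zf(z)$. Our \emph{goal} is to solve the Painlev\'e problem for $\Lambda_*$, that is, to describe the removable sets in metric terms.

The problem has a real-variable companion. A finite positive Borel measure $\mu$ on $\R^d$ is a \emph{Zygmund measure} if
$$
\|\mu\|_*:=\sup\frac{|\mu(R)-\mu(R')|}{|R|}<\infty,
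$$
the supremum being over congruent half-open axis-parallel cubes $R,R'$ with a common face. One asks for which compact sets $E\subset\R^d$ the quantity
$$
\gamma_+(E):=\sup\{\mu(E):\ \supp\mu\subseteq E,\ \|\mu\|_*\le1\}
$$
is positive. We first recall what happens for the neighboring function spaces.

\begin{enumerate}
\item Dolzhenko \cite{Dolzhenko} showed that the removable sets for the H\"older class of order $0<\alpha<1$ are the null sets of $(1+\alpha)$-dimensional Hausdorff measure. Uy \cite{Uy79} proved the same for Lipschitz functions, where the answer is zero area. For BMO the answer is zero length, by Kaufman \cite{Kaufman82}.

\item For bounded functions no Hausdorff measure gives the answer. Tolsa \cite{Tolsa03} solved the problem by proving that analytic capacity is comparable to its version for positive measures. He later showed that it is bilipschitz invariant \cite{Tolsa05}.
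\end{enumerate}

The class $\Lambda_*$ lies between the Lipschitz class and all the H\"older classes, but it behaves quite differently from them.

\begin{enumerate}
\item[(3)] Kahane \cite{Kahane} constructed a Zygmund measure on a compact subset of $\R$ of length zero. Uy \cite{Uy86} found a nonremovable set of area zero.

\item[(4)] Makarov \cite{Makarov} proved that Zygmund measures on $\R$ are absolutely continuous with respect to the Hausdorff measure with gauge $t\sqrt{\log\frac1t\log\log\log\frac1t}$, and that this is sharp. Conditions for removability in terms of Hausdorff measures and porosity, and examples showing their limitations, are due to Lord and O'Farrell \cite{LordOFarrell}, Kaufman \cite{Kaufman93}, Carmona and Donaire \cite{CarmonaDonaire}, and Donaire \cite{Donaire02,Donaire16}. See \cite{DoubtsovNicolau} for Zygmund measures in $\R^d$.

\item[(5)] More recently, Weisz Font \cite{Weisz} noted that no characterization of the supports of Zygmund measures was known. She found a new porosity-type obstruction, proposed a characterization by a capacity, and proved its necessity half.
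\end{enumerate}

To the best of our knowledge both problems have remained open, and it was not known whether they are equivalent.

\medskip

To state our solution, let $\calQ_n$, $n\ge0$, be the family of overlapping open cubes
$$
Q=x_Q+(-2^{-n},2^{-n})^d,\qquad x_Q\in2^{-n}\Z^d,
$$
and let $\calQ:=\bigcup_n\calQ_n$. The \emph{children} of $Q\in\calQ_n$ are the $3^d$ cubes $Q'\in\calQ_{n+1}$ contained in $Q$. We write $Q'\prec Q$, and we put $p(Q,Q'):=2^{-d-i}$ if $x_{Q'}$ and $x_Q$ differ in exactly $i$ coordinates. These weights are products of the weights $\frac14,\frac12,\frac14$, so
$$
Pu(Q):=\sum_{Q'\prec Q}p(Q,Q')u(Q')
$$
is an average.

\begin{defn}\label{def}
Let $E\subset\R^d$ be compact. For $Q\in\calQ_N$, set $c_E^N(Q):=\infty$ if $Q$ meets $E$, and $c_E^N(Q):=0$ otherwise. Extend $c_E^N$ to the earlier generations by
\begin{equation}\label{rec}
c_E^N(Q):=\min\left\{Pc_E^N(Q),\ 1+\min_{Q'\prec Q}c_E^N(Q')\right\}.
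\end{equation}
As $N\to\infty$, these numbers decrease to a limit $c_E(Q)\in[0,\infty]$. The \emph{Zygmund content} of $E$ is
$$
\calC(E):=\sum_{Q\in\calQ_0}c_E(Q).
$$
A \emph{strategy} $q$ assigns to each cube $Q$ a probability vector $q(Q,\cdot)$ on its children. It generates a Markov chain $X_0=Q,X_1,X_2,\dots$, whose \emph{Haar energy} is
$$
\E\sum_{j\ge0}\ \sum_{Q'\prec X_j}|q(X_j,Q')-p(X_j,Q')|.
$$
Let $h_E(Q)\in[0,\infty]$ be the infimum of this energy over the strategies for which there is a nonrandom $j$ with $X_j\cap E=\varnothing$ almost surely. The \emph{escape energy} of $E$ is
$$
\calH(E):=\sum_{Q\in\calQ_0}h_E(Q).
$$
\end{defn}

If the second entry in \eqref{rec} is replaced by $2^{n(d-s)}$ for $Q\in\calQ_n$, one obtains a version of the usual recursion for $s$-dimensional Hausdorff content. Our first result can therefore be read both as a Dolzhenko-type theorem and as a Tolsa-type theorem.

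\begin{thm}\label{main}
For a compact set $E\subset\R^d$, the following are equivalent:
\begin{enumerate}
\item[(a)] $E$ supports a nonzero distribution in the Besov space $B^0_{\infty,\infty}(\R^d)$;
\item[(b)] $E$ supports a nonzero Zygmund measure;
\item[(c)] $\calC(E)>0$;
\item[(d)] $\calH(E)>0$.
\end{enumerate}
When $d=2$, they hold if and only if $E$ is not removable. Moreover, if $\diam E\le1$, then
$$
\gamma_+(E)\simeq\calC(E)\simeq\calH(E),
$$
and for $d=2$ these quantities are also comparable to $\gamma_*(E)$. The constants depend only on $d$.
\end{thm}

The restriction on the diameter is a normalization, since both capacities are homogeneous under dilations.

In all the cases listed in (1) and (2), removability is bilipschitz invariant. This fails for $\Lambda_*$, and the recursion \eqref{rec} lets us find exactly how much regularity is needed. By a \emph{modulus of continuity} we mean a continuous, increasing, concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$.

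\begin{thm}\label{invariance}
Let $\omega$ be a modulus of continuity, and consider the condition
\begin{equation}\label{dini}
\int_0^{1/2}\frac{\omega(t)^2}{t\sqrt{\log(1/t)}}\,dt<\infty .
\end{equation}
\begin{enumerate}
\item Suppose that \eqref{dini} holds. Let $\Phi:\R^d\to\R^d$ be bilipschitz, and assume that $|\det D\Phi|$ has a representative with modulus of continuity $O(\omega)$. Then, for every compact $E$, we have $\calC(E)>0$ if and only if $\calC(\Phi(E))>0$. In particular, for $d=2$ the map $\Phi$ preserves removability.
\item Suppose that \eqref{dini} fails. Then there is a bilipschitz $C^1$ diffeomorphism of $\C$, whose derivative has modulus of continuity $O(\omega)$, that maps a nonremovable compact set onto a removable one.
\end{enumerate}
\end{thm}

Thus, for $\omega(t)=(\log\frac1t)^{-\alpha}$ near $0$, invariance holds exactly when $\alpha>\frac14$. Area-preserving bilipschitz maps always preserve removability. Part (2) shows that no bilipschitz invariant condition, such as one on Hausdorff measures, can characterize the removable sets.

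Our last result concerns approximation. Let $\lambda_*$ be the \emph{little Zygmund class}, the closed subspace of those $f\in\Lambda_*$ whose second differences are $o(|h|)$ uniformly. Equivalently, the mollifications of $f$ converge to $f$ in $\Lambda_*$. For an open set $U$, put $c_U:=\sup\{c_E:E\subset U\text{ compact}\}$. For $Q\in\calQ_n$, let
$$
\phi_Q(x):=\prod_{i=1}^d\bigl(1-2^n|x_i-(x_Q)_i|\bigr)_+,\qquad\psi_Q:=2^{nd}\phi_Q .
$$
The following is an analogue of the theorems of Vitushkin \cite{Vitushkin} for the uniform norm and of O'Farrell \cite{OFarrell} for H\"older norms.

\begin{thm}\label{approx}
Let $X\subset\C$ be compact, and let $f\in\lambda_*$ have compact support. Then $f$ is a limit in $\Lambda_*$ of functions in $\lambda_*$ that are holomorphic near $X$ if and only if there are positive numbers $\eps_n\to0$ such that
\begin{equation}\label{vit}
\left|\int_\C f\,\bar\partial\psi_Q\,dx\,dy\right|\le\eps_n\,c_{\C\setminus X}(Q),\qquad Q\in\calQ_n,\quad n\ge0 .
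\end{equation}
\end{thm}

Our method comes from the work of Hu and Zhou \cite{HuZhou} on Carleson measures for the Dirichlet-type spaces $\mathcal D^p_{p-1}$. They replace a holomorphic function by a distribution in $B^0_{p,p}$, and the distribution by its dyadic Whitney averages. They then split these averages, with respect to a second measure, into a martingale and a drift, and control the drift by a Haar energy. On a binary tree, the energy in Definition~\ref{def} would be $\sum_I|\nu(I_+)-\nu(I_-)|$, where $\nu$ is the law of the chain. This is the case $p=\infty$ of the sum in their Haar energy. Our scheme is
$$
\boxed{\ f\in\Lambda_*\ }\ \overset{\text{I}}{\longleftrightarrow}\
\boxed{\ \bar\partial f\in B^0_{\infty,\infty}\ }\ \overset{\text{II}}{\longleftrightarrow}\
\boxed{\ \text{Whitney averages}\ }\ \longleftrightarrow\
\boxed{\ \calH(E),\ \calC(E)\ }\,.
$$

\begin{rem}
There are two differences from \cite{HuZhou}. First, the second measure is not given in advance. We optimize over it, and \eqref{rec} is the Bellman equation of a control problem with comparable cost. Second, Haar coefficients do not characterize $B^0_{\infty,\infty}$. Dyadic martingales with bounded increments have long been used to study Zygmund measures \cite{Makarov}, but such a martingale need not come from a Zygmund measure, because neighboring cubes may be far apart in the tree. With overlapping cubes, a bound between each cube and its children is enough.
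\end{rem}

Sections~\ref{S2} and~\ref{S3} contain the two reductions. In Section~\ref{S4} we prove the drift estimate and its converse, a construction in the spirit of Frostman's lemma. Theorems~\ref{main}, \ref{invariance} and~\ref{approx} are proved in Sections~\ref{S5}, \ref{S6} and~\ref{S7}.

We write $a\lesssim b$ for $a\le Cb$, and $a\simeq b$ for $a\lesssim b\lesssim a$. Up to the end of Section~\ref{S5}, the constant $C$ depends only on $d$ and on any parameter shown as a subscript.

\section{Reduction I: from removable sets to Besov distributions}\label{S2}

Let $\{\Delta_j\}_{j\ge0}$ be the usual inhomogeneous Littlewood--Paley projections on $\R^d$, with smooth radial symbols. We write $B:=B^0_{\infty,\infty}(\R^d)$ for the space of tempered distributions $T$ with
$$
\|T\|_B:=\sup_{j\ge0}\|\Delta_jT\|_\infty<\infty .
$$
We use two standard facts; see \cite[Chapter~2]{Triebel}. First, $\|f\|_{\Lambda_*}\simeq\sup_j2^j\|\Delta_jf\|_\infty$. Second, for every test function $g$,
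\begin{equation}\label{dual}
|\langle T,g\rangle|\lesssim\|T\|_B\|g\|_{B^0_{1,1}},\qquad\text{where }\ \|g\|_{B^0_{1,1}}:=\sum_{j\ge0}\|\Delta_jg\|_1 .
\end{equation}
The next proposition is well known. We include the proof because we need the estimate with the seminorm $\|f\|_*$.

\begin{prop}\label{red1}
Let $d=2$.
\begin{enumerate}
\item If $f\in\Lambda_*$, then $\|\bar\partial f\|_B\lesssim\|f\|_{\Lambda_*}$. If, in addition, $f$ is holomorphic off a compact set of diameter at most $1$, then $\|\bar\partial f\|_B\lesssim\|f\|_*$.
\item If $T\in B$ is supported in a disc of radius $r$, then its Cauchy transform $f:=\frac1{\pi z}*T$ satisfies $\|f\|_{\Lambda_*}\lesssim_r\|T\|_B$, $\bar\partial f=T$, $f(\infty)=0$, and $\pi f'(\infty)=\langle T,1\rangle$.
\end{enumerate}
Consequently, a compact set is nonremovable if and only if it supports a nonzero element of $B$.
\end{prop}

\begin{proof}
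(1) Let $T=\bar\partial f$. The first estimate is Bernstein's inequality. For the second, note that an even kernel $k$ with integral zero satisfies
$$
k*f(z)=\frac12\int k(h)\bigl(f(z+h)+f(z-h)-2f(z)\bigr)\,dh .
$$
Apply this to the kernels of $\Delta_j$, $j\ge1$, and to the second derivatives of the kernel of $\Delta_0$. We get $\|\Delta_jT\|_\infty\lesssim2^j\|\Delta_jf\|_\infty\lesssim\|f\|_*$ for $j\ge1$, and $\|\nabla\Delta_0T\|_\infty\lesssim\|f\|_*$.

Every point is within distance $4$ of a closed unit disc that misses $\supp T$. Let $g$ be a translate of a fixed bump function of integral one, supported in that disc. Then $|\langle\Delta_0T,g\rangle|=|\sum_{j\ge1}\langle\Delta_jT,g\rangle|\lesssim\|f\|_*$. Together with the gradient bound, this gives $\|\Delta_0T\|_\infty\lesssim\|f\|_*$.

(2) The symbol of the Cauchy transform is homogeneous of degree $-1$ and smooth away from $0$. Hence $\|\Delta_jf\|_\infty\lesssim2^{-j}\|T\|_B$ for $j\ge1$. The function $k:=\Delta_0(\frac1{\pi z})$ is bounded together with all its derivatives. If $\chi$ is a cutoff equal to $1$ near the disc, then \eqref{dual} gives $|\Delta_0f(z)|=|\langle T,\chi\,k(z-\cdot)\rangle|\lesssim_r\|T\|_B$. The other assertions are the usual properties of the Cauchy transform.

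The last statement follows from (1), (2), Weyl's lemma and Liouville's theorem.
\end{proof}

\section{Reduction II: from Besov distributions to Whitney averages}\label{S3}

\subsection{Two elementary estimates}

Let $g$ be a compactly supported function of bounded variation, and write $\|\nabla g\|$ for its total variation. Then $\|\Delta_jg\|_1\lesssim2^{-j}\|\nabla g\|$ for $j\ge1$. Hence $g\in B^0_{1,1}$, and its mollifications converge to it in that space. By \eqref{dual}, this defines $\langle T,g\rangle$ for $T\in B$. If $T$ is a measure and $g$ is bounded and continuous $|T|$-almost everywhere, the pairing equals $\int g\,dT$.

\begin{lem}\label{atom}
Let $a$ be supported in a ball of radius $Ar$, where $A\ge1$, and suppose that $\int a=0$, $\|a\|_1\le A$ and $\|\nabla a\|\le A/r$. Then $|\langle T,a\rangle|\lesssim_A\|T\|_B$.
\end{lem}

\begin{proof}
We have $\|\Delta_0a\|_1\lesssim_A1$. For $j\ge1$, cancellation gives $\|\Delta_ja\|_1\lesssim_A2^jr$, and smoothness gives $\|\Delta_ja\|_1\lesssim_A(2^jr)^{-1}$. Sum the smaller of the two bounds and use \eqref{dual}.
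\end{proof}

\begin{lem}\label{synth}
Suppose that $\sum_{Q'\prec Q}b(Q,Q')=0$ and $\sum_{Q'\prec Q}|b(Q,Q')|\le\beta$ for all cubes $Q$ of generation at least $n$. Put
$$
G_k:=\sum_{Q\in\calQ_k}\sum_{Q'\prec Q}b(Q,Q')\phi_{Q'} .
$$
Then $\sum_{k\ge n}G_k$ converges in the sense of distributions, and $\|\sum_{k\ge n}G_k\|_B\lesssim\beta$.
\end{lem}

\begin{proof}
The cubes of $\calQ_k$ have bounded overlap, so $\|\nabla G_k\|_\infty\lesssim2^k\beta$. Hence $\|\Delta_jG_k\|_\infty\lesssim2^{k-j}\beta$ for $j>k$. Each inner sum is bounded by $\beta$, is supported in $\overline Q$, and has integral zero. By Poincar\'e's inequality on each $Q$,
$$
|\langle G_k,g\rangle|\lesssim2^{-k}\beta\|\nabla g\|_1
$$
for every Schwartz function $g$. This proves the convergence, and it gives $\|\Delta_jG_k\|_\infty\lesssim2^{j-k}\beta$ for $j\le k$. It remains to sum over $k$.
\end{proof}

\subsection{The Whitney model}

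The functions $\{\phi_Q\}_{Q\in\calQ_n}$ form a partition of unity, and $\int\psi_Q=1$. The refinement equation of the hat function reads
\begin{equation}\label{refine}
\phi_Q=2^d\sum_{Q'\prec Q}p(Q,Q')\phi_{Q'},\qquad\text{and}\qquad2^d\sum_{Q:\,Q'\prec Q}p(Q,Q')=1 .
\end{equation}
The second identity is the partition of unity evaluated at $x_{Q'}$.

Let $T$ be an element of $B$ or a finite measure. Its \emph{Whitney averages} are
$$
T_Q:=\langle T,\psi_Q\rangle,\qquad Q\in\calQ .
$$
They satisfy
\begin{equation}\label{mart}
T_Q=\sum_{Q'\prec Q}p(Q,Q')T_{Q'},\qquad\text{and}\qquad T_Q=0\ \text{ if }\ Q\cap\supp T=\varnothing .
\end{equation}
The first property follows from \eqref{refine}. For the second, note that $(\psi_Q-\delta)_+$ is compactly supported in $Q$, and that it tends to $\psi_Q$ uniformly and in $W^{1,1}$ as $\delta\downarrow0$. We set
$$
[T]_n:=\sup_{k\ge n}\ \sup_{Q\in\calQ_k}\ \max_{Q'\prec Q}|T_{Q'}-T_Q|,\qquad W_nT:=\sum_{Q\in\calQ_n}T_Q\phi_Q .
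$$

\begin{prop}\label{red2}
Let $T$ be an element of $B$ or a finite measure. Then
\begin{equation}\label{model}
\|T-W_nT\|_B\lesssim[T]_n\qquad\text{and}\qquad\|T\|_B\simeq\sup_{Q\in\calQ_0}|T_Q|+[T]_0 .
\end{equation}
For a finite positive measure $\mu$,
\begin{equation}\label{zyg}
[\mu]_0\lesssim\|\mu\|_*\lesssim\|\mu\|_B .
\end{equation}
In particular, $\mu$ is a Zygmund measure if and only if $\mu\in B$. In that case $\mu$ vanishes on hyperplanes.
\end{prop}

\begin{proof}
By \eqref{refine},
$$
W_{k+1}T-W_kT=2^d\sum_{Q\in\calQ_k}\sum_{Q'\prec Q}p(Q,Q')(T_{Q'}-T_Q)\phi_{Q'} .
$$
For a test function $g$, the functions $W_kg$ have uniformly bounded supports and gradients, and they tend to $g$ uniformly. They therefore tend to $g$ in $B^0_{1,1}$, and $\langle W_kT,g\rangle=\langle T,W_kg\rangle\to\langle T,g\rangle$. The first estimate in \eqref{model} now follows from \eqref{mart} and Lemma~\ref{synth}. Its case $n=0$ gives the upper bound for $\|T\|_B$. The lower bound follows from \eqref{dual} and from Lemma~\ref{atom} applied to $\psi_{Q'}-\psi_Q$.

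For $Q'\in\calQ_{n+1}$, the number $\mu_{Q'}$ is the mean of $\mu(R)/|R|$ over all cubes $R\subset Q'$ of side $2^{-n-1}$. A translation by $2^{-n-1}$ along a coordinate axis takes each such $R$ to an adjacent cube. Hence the averages of $\mu$ on two children of one cube differ by at most $2d\|\mu\|_*$, and \eqref{mart} gives $[\mu]_0\le2d\|\mu\|_*$.

Finally, let $\mu\in B$. Then $\mu_Q\lesssim(n+1)\|\mu\|_B$ on $\calQ_n$, so hyperplanes are $\mu$-null. Lemma~\ref{atom} applied to $(\one_R-\one_{R'})/|R|$ gives $\|\mu\|_*\lesssim\|\mu\|_B$.
\end{proof}

\section{Drift and transport on the graph of cubes}\label{S4}

Fix a compact set $E\subset\R^d$. Passing to the limit in \eqref{rec}, we find that
\begin{equation}\label{bellman}
c_E(Q)=\min\left\{Pc_E(Q),\ 1+\min_{Q'\prec Q}c_E(Q')\right\},\qquad Q\in\calQ .
\end{equation}
Also, $c_E(Q)$ depends only on $E\cap Q$, increases with $E$, and vanishes if $Q$ misses $E$.

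\subsection{The drift estimate}

\begin{lem}\label{drift}
We have $h_E\le2c_E$. If $T\in B$ is supported in $E$, and $\beta>0$ satisfies $[T]_n\le\beta$, then
$$
|T_Q|\le\beta\,h_E(Q)\le2\beta\,c_E(Q),\qquad Q\in\calQ_n .
$$
\end{lem}

\begin{proof}
Let $\{X_j\}$ be the chain of a strategy $q$, started at $Q$. By \eqref{mart}, the drift of $T_{X_j}$ is
$$
\E\left(T_{X_{j+1}}-T_{X_j}\mid X_j\right)=\sum_{Q'\prec X_j}\bigl(q(X_j,Q')-p(X_j,Q')\bigr)(T_{Q'}-T_{X_j}).
$$
Hence $|\E T_{X_j}-T_Q|$ is at most $\beta$ times the Haar energy, for every $j$. If $X_j$ misses $E$ almost surely, then $\E T_{X_j}=0$. Thus $|T_Q|\le\beta h_E(Q)$.

Now suppose that $c_E^N(Q)<\infty$. At a cube of generation less than $N$ where $c_E^N<Pc_E^N$, let the chain make a forced move to a child minimizing $c_E^N$. At every other cube, take $q=p$. By \eqref{rec}, up to generation $N$ the value $c_E^N(X_j)$ stays finite, and its sum with the number of forced moves made so far is a martingale. In generation $N$, a finite value means that the cube misses $E$ and that the value is $0$. So the strategy is admissible, and the expected number of forced moves is $c_E^N(Q)$. Each forced move contributes at most $2$ to the energy. Thus $h_E(Q)\le2c_E^N(Q)$, and we let $N\to\infty$.
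\end{proof}

\subsection{The transport lemma}

The next lemma goes in the opposite direction. It moves mass down the graph, guided by a subsolution of \eqref{bellman}.

\begin{lem}\label{transport}
Let $\{\beta_k\}$ be a nonincreasing sequence in $[0,\infty)$. Let $c:\calQ\to[0,\infty]$ vanish on the cubes that miss $E$, and assume that
$$
c(Q)\le Pc(Q)\qquad\text{and}\qquad c(Q)\le c(Q')+\beta_k,\qquad Q'\prec Q\in\calQ_k .
$$
Let $m:\calQ_n\to\C$ satisfy $|m|\le c$, and put $g_n:=\sum_{Q\in\calQ_n}m(Q)\phi_Q$. Then there are a complex measure $\nu$ supported in $E$ and compactly supported Lipschitz functions $g_k$, $k>n$, such that
$$
\nu(E)=\int g_n\qquad\text{and}\qquad\|\nu-g_k\|_B\lesssim\beta_k,\quad k\ge n .
$$
If $m\ge0$, then $\nu\ge0$.
\end{lem}

\begin{proof}
\textbf{Step I: Choice of a strategy.} If $c(Q)\in\{0,\infty\}$, put $q(Q,\cdot):=p(Q,\cdot)$. Suppose that $Q\in\calQ_k$ and $0<c(Q)<\infty$. The continuous function
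$$
t\longmapsto\sum_{Q'\prec Q}p(Q,Q')\min\{c(Q'),t\}
$$
is at most $c(Q)$ at $t=c(Q)$, and at least $c(Q)$ for large $t$. Choose $t\ge c(Q)$ at which it equals $c(Q)$, and set
$$
q(Q,Q'):=p(Q,Q')\,\frac{\min\{c(Q'),t\}}{c(Q)} .
$$
The numbers $\min\{c(Q'),t\}-c(Q)$ are at least $-\beta_k$ and have $p$-mean zero. So their absolute values have $p$-mean at most $2\beta_k$. Therefore, whenever $c(Q)<\infty$,
\begin{equation}\label{qprop}
c(Q)q(Q,Q')\le p(Q,Q')c(Q'),\qquad c(Q)\sum_{Q'\prec Q}|q(Q,Q')-p(Q,Q')|\le2\beta_k .
\end{equation}

\smallskip
\noindent\textbf{Step II: Moving the mass.} Extend $m$ to the later generations by
$$
m(Q'):=2^d\sum_{Q:\,Q'\prec Q}m(Q)q(Q,Q'),
$$
and put $g_k:=\sum_{Q\in\calQ_k}m(Q)\phi_Q$. The bound $|m|\le c$ persists. Indeed, if $c(Q')<\infty$, then $c$ is finite at every parent of $Q'$, and \eqref{qprop} and \eqref{refine} give
$$
|m(Q')|\le2^d\sum_{Q:\,Q'\prec Q}p(Q,Q')c(Q')=c(Q').
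$$
By \eqref{refine} again,
$$
g_{k+1}-g_k=2^d\sum_{Q\in\calQ_k}m(Q)\sum_{Q'\prec Q}\bigl(q(Q,Q')-p(Q,Q')\bigr)\phi_{Q'} .
$$
Cubes with $c(Q)=\infty$ contribute nothing here. By \eqref{qprop} and Lemma~\ref{synth}, the $g_k$ converge to a distribution $\nu$ with $\|\nu-g_k\|_B\lesssim\beta_k$.

The integral of $g_k$ does not depend on $k$. Moreover, $\|g_k\|_1\le2^{-kd}\sum_{Q\in\calQ_k}|m(Q)|$, and the right-hand side is nonincreasing in $k$. Since $|m|\le c$, the function $g_k$ vanishes outside the cubes of $\calQ_k$ that meet $E$. Hence $\nu$ is a finite measure on $E$ with the stated mass. It is positive if $m\ge0$ on $\calQ_n$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{S5}

\noindent\textbf{Step I: The equivalences.} Assume (a), and let $T\ne0$ be the distribution. Since $W_nT\to T$, some average $T_Q$ is nonzero. Lemma~\ref{drift} gives $c_E(Q)>0$. By \eqref{bellman}, $c_E$ is then positive at every ancestor of $Q$, which proves (c).

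Assume (c). Apply Lemma~\ref{transport} with $c=c_E$, $\beta_k=1$, $n=0$ and $m=\min\{c_E,1\}$. It produces a nonzero positive measure on $E$ that belongs to $B$. By Proposition~\ref{red2}, this gives (b). The same proposition shows that (b) implies (a).

If $\mu$ is a nonzero Zygmund measure on $E$, then Lemma~\ref{drift} and \eqref{zyg} give
\begin{equation}\label{upper}
\mu(E)=\sum_{Q\in\calQ_0}\mu_Q\lesssim\|\mu\|_*\,\calH(E).
\end{equation}
So (b) implies (d). Finally, (d) implies (c) because $\calH(E)\le2\calC(E)$. For $d=2$, condition (a) is equivalent to nonremovability by Proposition~\ref{red1}.

\medskip
\noindent\textbf{Step II: The estimates.} Let $\diam E\le1$. By \eqref{upper},
$$
\gamma_+(E)\lesssim\calH(E)\le2\calC(E).
$$
Each $Q\in\calQ_0$ has two grandchildren, at opposite corners, that cannot both meet $E$. Hence $c_E\le2$ on $\calQ_0$. Lemma~\ref{transport} with $m=c_E$ now gives a positive measure $\mu$ on $E$ with
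$$
\mu(E)=\calC(E)\qquad\text{and}\qquad\|\mu\|_B\lesssim1 .
$$
By \eqref{zyg}, $\calC(E)\lesssim\gamma_+(E)$.

Let $d=2$. By Proposition~\ref{red1}(2), the Cauchy transform of $\mu$ shows that $\calC(E)\lesssim\gamma_*(E)$. Conversely, let $f$ be admissible for $\gamma_*(E)$, and put $T=\bar\partial f$. By Liouville's theorem, $f$ is the Cauchy transform of $T$. Proposition~\ref{red1}(1) and \eqref{model} give $[T]_0\lesssim1$. By Lemma~\ref{drift},
$$
\pi|f'(\infty)|=\Big|\sum_{Q\in\calQ_0}T_Q\Big|\lesssim\calH(E).
$$
Thus $\gamma_*(E)\lesssim\calH(E)$, and the proof is complete. \qed

\begin{rem}\label{little}
Positive measures also suffice for the little Zygmund class: $E$ is nonremovable for $\lambda_*$ if and only if it supports a positive measure $\mu\ne0$ with $[\mu]_n\to0$.

To see this, let $f\in\lambda_*$ and $T=\bar\partial f$. Then $T$ is a limit in $B$ of Lipschitz functions, so $[T]_n\to0$ by \eqref{model}. If $T\ne0$ is supported in $E$, apply Lemma~\ref{transport} with $c(Q)=m(Q)=|T_Q|$ and $\beta_k=[T]_k$, starting from a generation in which $m\not\equiv0$. The resulting measure is again a limit in $B$ of Lipschitz functions. Conversely, if $[\mu]_n\to0$, then $W_n\mu\to\mu$ in $B$. The Cauchy transform of $W_n\mu$ has a uniformly continuous gradient, so that of $\mu$ lies in $\lambda_*$.
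\end{rem}

\section{Proof of Theorem~\ref{invariance}}\label{S6}

In this section, constants may depend on $\omega$ and on the map. By Cauchy condensation, \eqref{dini} is equivalent to
\begin{equation}\label{dinisum}
\sum_{k\ge0}2^{k/2}\,\omega\bigl(2^{-2^k}\bigr)^2<\infty .
\end{equation}

\subsection{Sufficiency of the integral condition}

The inverse of $\Phi$ satisfies the same hypotheses as $\Phi$. So it is enough to assume that $E$ supports a Zygmund measure $\mu\ne0$ and to prove that $\calC(\Phi(E))>0$. The image $\nu:=\Phi_*\mu$ need not be a Zygmund measure. We show that its averages nevertheless give a lower bound in \eqref{rec}.

\medskip
\noindent\textbf{Step I: The drift created by $\Phi$.} Let $w\,dy$ be the image of Lebesgue measure under $\Phi$. Fix $K\ge1$ such that $1/K\le w\le K$ and the oscillation of $w$ on each cube of $\calQ_n$ is at most $K\omega(2^{-n})$. Put
$$
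M(Q):=\frac{\nu_Q}{w_Q}=\int\frac{\psi_Q\circ\Phi}{w_Q}\,d\mu .
$$
Each function $(\psi_Q\circ\Phi)/w_Q$ has Lebesgue integral one, and Lemma~\ref{atom} applies to the difference of those belonging to a cube and its child. After multiplying $\mu$ by a positive constant, we may therefore assume that $|M(Q')-M(Q)|\le1$ for $Q'\prec Q$. Define $a_Q,\sigma_Q\ge0$ and $V(Q)$ by
$$
a_Q^2:=\sum_{Q'\prec Q}p(Q,Q')(M(Q')-M(Q))^2,\qquad
\sigma_Q^2:=\sum_{Q'\prec Q}p(Q,Q')(w_{Q'}-w_Q)^2,
$$
and $V(Q):=(w^2)_Q-(w_Q)^2$. By \eqref{mart}, we have $\sum_{Q'\prec Q}p(Q,Q')w_{Q'}(M(Q')-M(Q))=0$. Equivalently,
$$
w_Q\bigl(PM(Q)-M(Q)\bigr)=-\sum_{Q'\prec Q}p(Q,Q')(w_{Q'}-w_Q)(M(Q')-M(Q)).
$$
By the Cauchy--Schwarz inequality, and by \eqref{mart} for $w$ and $w^2$,
\begin{equation}\label{cov}
|PM(Q)-M(Q)|\le K\sigma_Qa_Q,\qquad V(Q)-PV(Q)=\sigma_Q^2 .
\end{equation}

\medskip
\noindent\textbf{Step II: A subsolution between generations $N$ and $2N$.} Let $N$ be a power of $2$, and put
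$$
\eps=\eps_N:=K\omega(2^{-N}),\qquad\eta=\eta_N:=\eps^2\sqrt N,\qquad A:=\tfrac32K^2 .
$$
By \eqref{dinisum}, $\sum_N\eta_N<\infty$, the sum being over powers of $2$. Hence $\eps_N\lesssim N^{-1/4}$, and $\sum_N\eps_N<\infty$ as well. Fix a power $N_0$ of $2$ such that $K\eps+2A\eta\le\frac12$ for $N\ge N_0$. For such $N$, for $N\le n\le2N$ and for $x\ge0$, let
$$
F_n(x):=x-A\eta\left(\sqrt N\bigl(1-e^{-x/\sqrt N}\bigr)+\frac{2N-n}{N}\,x\right).
$$
Then $F_n(0)=0$, and
$$
1-2A\eta\le F_n'\le1,\qquad F_n''(x)=A\eps^2e^{-x/\sqrt N},\qquad F_{n+1}(x)-F_n(x)=A\eps^2\frac{x}{\sqrt N}.
$$
Let $Q\in\calQ_n$ with $N\le n<2N$, and put $y:=M(Q)/\sqrt N$. We use Taylor's formula, \eqref{cov}, and the inequalities $a_Q\le1$ and $y+e^{-y}\ge1$, and obtain
\begin{align*}
P[F_{n+1}\circ M](Q)-F_n(M(Q))
&\ge A\eps^2y-K\sigma_Qa_Q+\tfrac12A\eps^2e^{-y-1}a_Q^2\\
&\ge\tfrac14K^2\eps^2a_Q^2-K\sigma_Qa_Q\ \ge\ -\eps^{-2}\sigma_Q^2 .
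\end{align*}
Define $u(Q):=F_n(M(Q))-\eps^{-2}V(Q)$ for $Q\in\calQ_n$, $N\le n\le2N$. Since $0\le V\le\eps^2$ on these generations,
\begin{equation}\label{usize}
(1-2A\eta)M-1\le u\le M .
\end{equation}
For $n<2N$, the preceding estimate and \eqref{cov}, together with the properties of $F_n$, give
\begin{equation}\label{usub}
u(Q)\le Pu(Q),\qquad u(Q)\le u(Q')+2\quad\text{for }Q'\prec Q .
\end{equation}

\medskip
\noindent\textbf{Step III: Iteration.} Let $N'\ge2N$ be a power of $2$, and write $c:=c^{N'}_{\Phi(E)}$.

\smallskip
\noindent\emph{\underline{Claim}: Let $0<\theta\le\frac1{2K}$. If $c(Q)\ge\theta\nu_Q$ on $\calQ_{2N}$, then $c(Q)\ge\theta'\nu_Q$ on $\calQ_N$, where}
$$
\theta':=\theta(1-K\eps)(1-2A\eta-\eps).
$$

We prove the inequality on $\calQ_n$ by backward induction from $n=2N$. Let $Q\in\calQ_n$ with $N\le n<2N$.

Suppose first that $M(Q)\ge1/\eps$. Put $w_0:=\inf_Qw$, so that $w_0\ge(1-K\eps)w_Q$. On the descendants of $Q$ in $\calQ_{2N}$ we have $\theta w_0u\le\theta w_0M\le c$. Since $2\theta w_0\le1$, it follows from \eqref{usub} and \eqref{rec} that the inequality $\theta w_0u\le c$ passes from the children of a cube to the cube itself. Hence it holds at $Q$, and \eqref{usize} gives
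$$
c(Q)\ge\theta w_0(1-2A\eta-\eps)M(Q)\ge\theta'\nu_Q .
$$

Suppose next that $M(Q)<1/\eps$. Then for every $Q'\prec Q$,
$$
|\nu_{Q'}-\nu_Q|\le w_{Q'}|M(Q')-M(Q)|+M(Q)|w_{Q'}-w_Q|\le K+1\le1/\theta' .
$$
By the induction hypothesis and \eqref{mart}, both entries of the minimum in \eqref{rec} are at least $\theta'\nu_Q$. This proves the claim.

\smallskip
On $\calQ_{N'}$ we have $c(Q)\ge\nu_Q/(2K)$, because $\nu$ is supported in $\Phi(E)$. Apply the claim successively with $N=N'/2,N'/4,\dots,N_0$. Since $\sum_N(\eps_N+\eta_N)<\infty$, we get $c(Q)\ge\theta_\infty\nu_Q$ on $\calQ_{N_0}$, with $\theta_\infty>0$ independent of $N'$. Letting $N'\to\infty$, we see that $c_{\Phi(E)}$ is positive at some cube. By \eqref{bellman}, $\calC(\Phi(E))>0$. This proves part (1).

\subsection{Necessity of the integral condition}

Assume that the series in \eqref{dinisum} diverges. We first work on the line. An interval of \emph{generation} $n$ now means an interval $[j4^{-n},(j+1)4^{-n})$. It has four children, and $\langle g\rangle_I$ denotes the mean of $g$ over $I$.

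\medskip
\noindent\textbf{Step I: Kahane's set.} We recall the construction of \cite{Kahane}. Give the children of each interval the \emph{signs} $-1,+1,+1,-1$, from left to right. Put $M([0,1)):=1$, and $M:=0$ on the other intervals of generation $0$. If $M(I)>0$, the value of $M$ at a child of $I$ is $M(I)$ plus the sign of that child. If $M(I)=0$, the value at each child is $0$.

By induction, the values at adjacent intervals of one generation differ by at most $2$. Let $F_n$ be the primitive, vanishing at $0$, of the step function defined by $M$ in generation $n$. Then $\|F_{n+1}-F_n\|_\infty\le4^{-n}$. Comparing the limit $F$ with $F_n$ for $4^{-n}\simeq h$, we find that $|F(x+h)+F(x-h)-2F(x)|\lesssim h$. Thus $\kappa:=dF$ is a Zygmund measure, and $\kappa(I)=M(I)|I|$. Let $E_0:=\supp\kappa\subseteq[0,1]$.

\medskip
\noindent\textbf{Step II: Parameters.} For $k\ge1$, put
$$
N_k:=2^k,\qquad\delta_k:=4^{-4N_k},\qquad\alpha_k:=\omega(\delta_k)-\omega(\delta_{k+1}).
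$$
The sequence $2^{k/4}\omega(\delta_k)=\sum_{j\ge k}2^{(k-j)/4}\,2^{j/4}\alpha_j$ is not in $\ell^2$. By Young's inequality, neither is $2^{k/4}\alpha_k$. Hence the numbers
$$
\eps_k:=\min\{\alpha_k,2^{-k/4}\},\qquad\eta_k:=\eps_k^2\sqrt{N_k}\le1
$$
satisfy $\sum\eta_k=\infty$. The indices with $\eps_k<2^{-k/3}$ contribute a finite amount to this sum. So we can choose a set $\calK$ of large integers, all congruent modulo $3$, such that $\eps_k\ge2^{-k/3}$ on $\calK$ and $\sum_{k\in\calK}\eta_k=\infty$. From now on, the indices $j$ and $k$ range over $\calK$. Set
$$
L_k:=1+\sum_{j\le k}\eta_j,\qquad\ell_k:=\left\lceil\frac{L_k^2}{\eps_k^2}\right\rceil,\qquad m_k:=\left\lfloor\frac{N_k}{\ell_k+1}\right\rfloor .
$$
We have $\ell_k\le1+(k+1)^22^{2k/3}$. Thus $\ell_k/N_k\to0$, and $m_k\ge1$ if $\min\calK$ was chosen large enough. Moreover, $m_k/\sqrt{N_k}\simeq\eta_k/L_k^2$. By the Abel--Dini theorem, $\sum\eta_k/L_k^2$ converges and $\sum\eta_k/L_k$ diverges. Therefore
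\begin{equation}\label{series}
\sum_k\frac{m_k}{\sqrt{N_k}}<\infty,\qquad\sum_k\frac{m_kL_k}{\sqrt{N_k}}=\infty .
\end{equation}

\medskip
\noindent\textbf{Step III: The diffeomorphism.} For each $k$ we define a step function $H_k$. Mark all intervals of generation $N_k$, and repeat the following \emph{cycle} $m_k$ times. Let $I$ be one of the most recently marked intervals, and let $I'\subset I$ lie $\ell_k$ generations below it. Let $s(I')\in\{-1,0,1\}$ be the sign of the sum of the $\ell_k$ signs met on the way from $I$ to $I'$. Mark the first child $I''$ of $I'$, and set
$$
H_k:=1-\tfrac43\eps_ks(I')\qquad\text{on }I'\setminus I'' .
$$
On the intervals marked in the last cycle, set $H_k:=1$.

The function $H_k$ has period $4^{-N_k}$, and it is constant on the intervals of generation $2N_k$. By symmetry, $s$ has mean zero in each $I$. Backward induction on the cycles then gives
\begin{equation}\label{means}
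\langle H_k\rangle_I=\langle H_k\rangle_{I''}=1,\qquad\langle H_k\rangle_{I'}=1-\eps_ks(I').
\end{equation}
Let $\widetilde H_k(x)$ be the mean of $H_k$ over $[x-\delta_k,x+\delta_k]$, and define
$$
J:=\prod_k\widetilde H_k,\qquad\Phi_0(x):=\int_0^xJ(t)\,dt .
$$
Since the $\eps_k$ are small and summable, $J\simeq1$. For $t=|x-y|$,
$$
|J(x)-J(y)|\lesssim\sum_k\eps_k\min\{1,t/\delta_k\}.
$$
The terms with $\delta_k\le t$ add up to at most $\omega(t)$, because $\eps_k\le\alpha_k$. The ratios $\eps_k/\delta_k$ grow at least geometrically along $\calK$, so the sum of the remaining terms is comparable to the last of them. By concavity, that term is at most $t\omega(\delta_k)/\delta_k\le\omega(t)$. Thus $\Phi_0$ is a bilipschitz $C^1$ diffeomorphism, and $\Phi_0'$ has modulus of continuity $O(\omega)$.

We also need the means of $J$. Let $A_k:=\prod_{j<k}\widetilde H_j$. Its Lipschitz constant is $O(1/\delta_{k-3})=O(2^{N_k})$, so it oscillates by $O(2^{-N_k})$ on intervals of generation $N_k$. Write
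$$
J=A_k\widetilde H_k+\sum_{j>k}A_j(\widetilde H_j-1),
$$
and let $R$ be an interval of generation between $N_k$ and $2N_k$. Since $\widetilde H_j-1$ has mean zero on each interval of generation $N_j$, the $j$-th term of the sum has mean $O(2^{-N_j})$ on $R$. Also, $\widetilde H_k=H_k$ on $R$ outside a subset of relative measure at most $2\cdot4^{-2N_k}$. Hence
$$
\langle J\rangle_R=A_k(x)\langle H_k\rangle_R+O(2^{-N_k}),\qquad x\in R .
$$
Apply this to $I'$ and $I''$ with the same point $x\in I''$. By \eqref{means},
\begin{equation}\label{Jmeans}
\langle J\rangle_{I'}=(1-\eps_ks(I'))\langle J\rangle_{I''}+O(2^{-N_k}).
\end{equation}

\medskip
\noindent\textbf{Step IV: A strategy of small cost.} Let $\lambda$ be a Zygmund measure supported in $\Phi_0(E_0)$. We shall prove that $\lambda=0$. Put
$$
D(I):=\frac{\lambda(\Phi_0(I))}{|\Phi_0(I)|},\qquad Z(I):=\frac{\lambda(\Phi_0(I))}{|I|}=D(I)\langle J\rangle_I .
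$$
By Proposition~\ref{red2} and Lemma~\ref{atom}, we may normalize $\lambda$ so that $D$ changes by at most $1$ from an interval to a child. Since $\lambda$ has no atoms, $D(I)=0$ whenever $M(I)=0$. Passing $M(I)$ times to the first child, we deduce that $D(I)\le M(I)$ for all $I$. In particular, $Z\lesssim M$.

Let $I,I',I''$ belong to a cycle of $H_k$. We have $D(I')\le D(I'')+1$ and $D(I'')\le2N_k+1$. So \eqref{Jmeans} gives $Z(I')\le(1-\eps_ks(I'))Z(I'')+C$. Averaging over $I'$, and recalling that $Z(I)=0$ if $M(I)=0$, we get
\begin{equation}\label{cycle}
Z(I)\le\sum_{I'}4^{-\ell_k}(1-\eps_ks(I'))\,Z(I'')+C\,\one_{\{M(I)>0\}} .
\end{equation}

Fix $k_0$. We define a random nested sequence of intervals $I_n$ of generation $n$, with $I_0=[0,1)$. For each $k\ge k_0$, starting in generation $N_k$, run through the $m_k$ cycles of $H_k$, passing from $I$ to $I''$ with probability $4^{-\ell_k}(1-\eps_ks(I'))$. At all other times, choose a child uniformly. Write $M_n:=M(I_n)$. Uniform moves preserve the mean of $Z$, so \eqref{cycle} yields
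\begin{equation}\label{cost}
\lambda(\R)=Z(I_0)\lesssim\liminf_{j\to\infty}\E M_{N_j}+\sum_{k\ge k_0}m_k\,\PP(M_{N_k}>0),
\end{equation}
with a constant independent of $k_0$.

\medskip
\noindent\textbf{Step V: The biased walk.} We write $\E_0$ and $\PP_0$ when all signs are independent and uniform. In that case $M_n$ is a simple random walk started at $1$ and absorbed at $0$. By the reflection principle, $\PP_0(M_n>0)\lesssim n^{-1/2}$. Hence $\E_0M_n^2=1+\sum_{i<n}\PP_0(M_i>0)\lesssim n^{1/2}$.

Under $\PP$, the sign vectors of the cycles and the signs outside the cycles are independent. In a cycle of $H_k$, the last sign is $-1$, and the first $\ell_k$ signs have density $1-\eps_k\sgn S$, where $S$ is their sum. Harris's inequality \cite{Harris} states that two coordinatewise nondecreasing functions of independent signs have nonnegative covariance. Since $\E_0\sgn S=0$, replacing the signs of one cycle by uniform signs can only increase the expectation of a nondecreasing function. Now $M_n$ is a nonnegative nondecreasing function of the signs. Consequently,
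\begin{equation}\label{dom}
\PP(M_n>0)\lesssim n^{-1/2},\qquad\E M_n^2\lesssim n^{1/2}.
\end{equation}
For the same reason, the conditional mean of $M$ does not increase over a cycle.

Suppose that a cycle of $H_k$ starts from a value $x\ge10\sqrt{\ell_k}$, and let $Y$ be the value after $\ell_k$ steps. The variable $x+S-Y$ is the sum of the signs after absorption. By Kolmogorov's maximal inequality,
$$
\E_0(x+S-Y)^2\le\ell_k\,\PP_0(Y=0)\le\frac{\ell_k^2}{x^2}\le\frac{\ell_k}{100}.
$$
By H\"older's inequality, $\E_0|S|\ge(\E_0S^2)^{3/2}(\E_0S^4)^{-1/2}\ge\sqrt{\ell_k/3}$. Hence $\E_0(Y\sgn S)\ge\sqrt{\ell_k}/3$. The conditional mean of $M$ at the end of the cycle is therefore at most
\begin{equation}\label{gain}
\E_0\bigl(Y(1-\eps_k\sgn S)\bigr)\le x-\tfrac13\eps_k\sqrt{\ell_k}\le x-\tfrac13L_k .
\end{equation}

Along the times that are not interior to a cycle, $\E M_n$ decreases to a limit $b\ge0$. We claim that $b=0$. If a cycle of $H_k$ starts at time $n$, then $N_k\le n\le2N_k$. By \eqref{dom} and the Cauchy--Schwarz inequality,
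$$
b\le\E M_n\lesssim\sqrt{\ell_k/N_k}+N_k^{1/4}\,\PP\bigl(M_n\ge10\sqrt{\ell_k}\bigr)^{1/2}.
$$
If $b>0$, the last probability is $\gtrsim b^2/\sqrt{N_k}$ for all large $k$. By \eqref{gain}, the cycles of $H_k$ then lower $\E M_n$ by $\gtrsim b^2m_kL_k/\sqrt{N_k}$ in total. Since $0\le\E M_n\le1$, this contradicts the divergence in \eqref{series}. Thus $b=0$.

Now \eqref{cost} and \eqref{dom} give $\lambda(\R)\lesssim\sum_{k\ge k_0}m_k/\sqrt{N_k}$. Letting $k_0\to\infty$ and using \eqref{series}, we conclude that $\lambda=0$.

\medskip
\noindent\textbf{Step VI: Passage to the plane.} Let
$$
E:=E_0\times[0,1],\qquad\Phi(x+iy):=\Phi_0(x)+iy .
$$
Take a nonzero Lipschitz function $\chi\ge0$ supported in $[0,1]$, and put $\mu:=\kappa\otimes\chi\,dy$. The Whitney averages of $\mu$ are products of those of $\kappa$ and $\chi$. In generation $n$, the first factor is $O(n+1)$ with increments $O(1)$, and the second is $O(1)$ with increments $O(2^{-n})$. Hence $[\mu]_0<\infty$, and $E$ is nonremovable by Propositions~\ref{red2} and~\ref{red1}.

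Let $\sigma$ be a Zygmund measure on $\Phi(E)=\Phi_0(E_0)\times[0,1]$, and let $\lambda$ be its projection to the real axis. For adjacent intervals $R,R'$ of length $h\le1$, summing over at most $1+1/h$ pairs of adjacent squares gives $|\lambda(R)-\lambda(R')|\le2h\|\sigma\|_*$. Since $\lambda$ is finite, it is a Zygmund measure on $\Phi_0(E_0)$. Therefore $\lambda=0$, and so $\sigma=0$. By Theorem~\ref{main}, $\Phi(E)$ is removable. This proves part (2). \qed

\section{Proof of Theorem~\ref{approx}}\label{S7}

Put $T:=\bar\partial f$ and $U:=\C\setminus X$. The left-hand side of \eqref{vit} is $|T_Q|$, and $[T]_n\to0$ by Remark~\ref{little}.

\medskip
\noindent\textbf{Step I: Necessity.} Let $f_j\to f$ in $\Lambda_*$, with each $f_j$ holomorphic near $X$. Multiply by a fixed smooth cutoff equal to $1$ near $X\cup\supp f$. We may then assume that $T^j:=\bar\partial f_j$ is supported in a compact subset of $U$. By Propositions~\ref{red1} and~\ref{red2}, $T^j\to T$ in $B$ and $[T^j]_n\to[T]_n$. For fixed $n$ and large $j$, Lemma~\ref{drift} gives
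$$
|T^j_Q|\le2\bigl([T]_n+2^{-n}\bigr)c_U(Q),\qquad Q\in\calQ_n .
$$
Letting $j\to\infty$, we obtain \eqref{vit}.

\medskip
\noindent\textbf{Step II: Sufficiency.} Assume \eqref{vit}. Fix a closed disc $\Omega$ containing every cube of $\calQ$ that meets $\supp f$. Given $n$, only finitely many $Q\in\calQ_n$ have $T_Q\ne0$, and all of them lie in $\Omega$. So there is a compact set $E\subset U\cap\Omega$ with $|T_Q|\le2\eps_nc_E(Q)$ for all $Q\in\calQ_n$.

Apply Lemma~\ref{transport} with $c=2\eps_nc_E$, $\beta_k=2\eps_n$ and $m(Q)=T_Q$. It gives a complex measure $\nu$ on $E$ with $\|\nu-W_nT\|_B\lesssim\eps_n$. The Cauchy transform $g$ of $\nu$ is holomorphic near $X$. Since $f$ is the Cauchy transform of $T$, Proposition~\ref{red1}(2) and \eqref{model} yield
$$
\|f-g\|_{\Lambda_*}\lesssim_\Omega\|T-\nu\|_B\lesssim[T]_n+\eps_n .
$$
Let $\rho$ be a mollifier with sufficiently small support. Then $g*\rho$ belongs to $\lambda_*$ and is holomorphic near $X$, and
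$$
\|f-g*\rho\|_{\Lambda_*}\le\|f-f*\rho\|_{\Lambda_*}+\|f-g\|_{\Lambda_*}.
$$
Choosing first $n$ and then $\rho$, we make the right-hand side as small as we wish. \qed

\end{document}
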